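\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\Bbbk}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\mmod}{\text{-}\mathrm{mod}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
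\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\sgn}{sgn}

\title[Hilbert schemes in every characteristic]{Hilbert schemes and Cherednik algebras in every characteristic via Schur algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a derived McKay correspondence for the Hilbert scheme of $n$ points in the plane which holds over the integers. The skew group algebra of $S_n$, which has infinite global dimension in characteristic $p\leq n$, is replaced by its Schur algebra, and the equivalence comes from a Procesi bundle defined over $\Z$. We deduce the correspondence in every characteristic for Hilbert schemes of all smooth quasi-projective surfaces, including those attached to $G(\ell,1,n)$. We also obtain a localization theorem for the rational Cherednik algebra of $S_n$ at every prime and every parameter.
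\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the relationship between rational Cherednik algebras and Hilbert schemes in positive characteristic, which Webster \cite[\S 3.6]{W1} proposed as a further use of the Dunkl--Opdam presentation. This relationship has two parts. The first is the derived McKay correspondence
\begin{equation}\label{eq:BKR}
D^b(\Coh \Hilb^n(\mathbb{A}^2_\K))\cong D^b(\K[x_1,y_1,\dots,x_n,y_n]\rtimes S_n\mmod),
\end{equation}
proved in characteristic $0$ by Bridgeland, King and Reid \cite{BKR} and Haiman \cite{H1,H2}. The second is its quantization, the localization theorem of Bezrukavnikov, Finkelberg and Ginzburg \cite{BFG}, proved for $p\gg 0$. The extensions to wreath products and Coulomb branches \cite{BK,BF,W2} likewise concern characteristic $0$ or large characteristic. For $p\leq n$, the statement \eqref{eq:BKR} is false: the trivial module has self-extensions in infinitely many degrees, which cannot happen on a smooth variety.

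We show that there is a replacement for \eqref{eq:BKR} which is true at all primes. Our main result, Theorem \ref{th:main}, is that for $\K=\Z$ or any field,
\begin{equation}\label{eq:main}
D^b(\Coh \Hilb^n(\mathbb{A}^2_\K))\cong D^b(\Lambda_\K\mmod),\qquad
\Lambda_\K=\big(\Mat_n(\K[x,y])^{\otimes n}\big)^{S_n}.
\end{equation}
If $n!$ is invertible, this is equivalent to \eqref{eq:BKR}. In general, it says that the Hilbert scheme is governed by the polynomial representations of $GL_n$ of degree $n$, in place of the representations of $S_n$. A point-counting McKay correspondence for these schemes is known in all characteristics, by work of Wood and Yasuda \cite{WY}. We know of no earlier derived one covering $p\leq n$.

In Section \ref{sec:schur}, we introduce $\Lambda$ and check that it is Cohen--Macaulay and has finite global dimension. In Section \ref{sec:basis}, we prove an integral freeness theorem for partially symmetric polynomials which vanish to a given order on the diagonals. The argument is modeled on the bases of straight-line diagrams in \cite[\S 3.3]{W1} and the Schubert bases of Coulomb branches \cite{BFN}. We carry it out with affine Springer fibers, whose rational homology was computed by Goresky, Kottwitz and MacPherson \cite{GKM1} and related to Haiman's work by Kivinen \cite{Ki}.

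In Section \ref{sec:hilb}, we prove \eqref{eq:main}, taking the characteristic $0$ theorem as input. Along the way, we show that the normalized isospectral Hilbert scheme over $\Z$ is flat of degree $n!$ over the Hilbert scheme. Using freeness over the $y$-variables to control depth is Haiman's idea. We combine it with a duality argument of Hartshorne and Ogus \cite{HO}, and with the observation that the prime $p$ supplies one more unit of depth, which is exactly what that argument needs. We then pass to arbitrary surfaces.

In Section \ref{sec:cherednik}, we deform \eqref{eq:main} to a localization theorem for the Schur algebra of the rational Cherednik algebra, with no restriction on the prime or the parameters.

\section{The Schur algebra}\label{sec:schur}

Let $A=\Z[x,y]$, and put
\[\bA=A^{\otimes n}=\Z[\mathbf{x},\mathbf{y}],\qquad X=\Spec \bA^{S_n},\qquad B=\Z[\mathbf{y}]^{S_n},\]
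where $\mathbf{x}=(x_1,\dots,x_n)$ and $\mathbf{y}=(y_1,\dots,y_n)$. A subscript $\K$ denotes base change. Modules over algebras are right modules, and $\Lambda\mmod$ denotes the finitely generated ones.

For a free module $M$ over $\Z$ or a field, let $\Gamma^nM=(M^{\otimes n})^{S_n}$. Since $M^{\otimes n}$ is a permutation module, this commutes with base change. We also have $\Gamma^n(M\oplus M')=\bigoplus_a\Gamma^aM\otimes\Gamma^{n-a}M'$.

\begin{definition}
Let $\mathsf{T}=(\Z^n)^{\otimes n}$. The {\bf Schur algebra} of the plane is
\[\Lambda=\Gamma^n(\Mat_n(A))=(\bA\otimes\End \mathsf{T})^{S_n}=\End_{\bA\rtimes S_n}(\mathsf{T}\otimes \bA).\]
\end{definition}

This is a generalized Schur algebra in the sense of \cite{EK}. The module $\mathsf{T}$ is the sum of the permutation modules on cosets of the Young subgroups $S_\lambda$, for $\lambda\in\Z_{\geq0}^n$ with sum $n$. The projection $e$ to the summand $\lambda=(1,\dots,1)$ satisfies $e\Lambda e=\bA\rtimes S_n$, and it gives a Morita equivalence once $n!$ is inverted.

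\begin{lemma}\label{lem:CM}
The algebra $\Lambda$ is a maximal Cohen--Macaulay module over $\bA^{S_n}$.
\end{lemma}
\begin{proof}
The group $S_n$ permutes the matrix units of $\End\mathsf{T}$, with stabilizers conjugate to Young subgroups. Thus $\Lambda$ is a direct sum of modules $\bA^{S_\nu}$. Blum-Smith and Marques \cite{BM} prove that a permutation group generated by transpositions, double transpositions and $3$-cycles has Cohen--Macaulay invariants over every field. The group $S_\nu$ acts on our $2n$ variables as a group generated by double transpositions. So $\bA^{S_\nu}$ is flat over $\Z$ with Cohen--Macaulay fibers. It is therefore a Cohen--Macaulay domain, finite over the normal domain $\bA^{S_n}$.
\end{proof}

\begin{lemma}\label{lem:gldim}
If $\K$ is $\Z$ or a field, then $\Lambda_\K$ has finite global dimension.
\end{lemma}
\begin{proof}
Since $\Lambda_\K$ is finite over a central Noetherian subring, it suffices to bound the projective dimensions of its simple modules. We do this for $\K$ an algebraically closed field, with a bound depending only on $n$. Other fields follow by descent, and $\Z$ follows because every simple $\Lambda$-module is killed by a prime.

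Let $L$ be simple. It is supported at a closed point $\fm\in X_\K$, that is, at a cycle on the plane. Let $I\subset A_\K$ be the radical ideal of the support $\Sigma$ of this cycle, and consider the surjection
\[\Lambda_\K\to\bar\Lambda=\Gamma^n(\Mat_n(A_\K/I)).\]
An element $z$ of the kernel is an invariant matrix over $\bA_\K$ which vanishes on $\Sigma^n$, and hence at every point above $\fm$. So $1+z$ is invertible after localizing at $\fm$, and its inverse is again invariant. Thus the kernel lies in the Jacobson radical of $(\Lambda_\K)_\fm$, and $L$ is a $\bar\Lambda$-module.

Since $A_\K/I\cong\K^\Sigma$, the algebra $\bar\Lambda$ is a product of tensor products of classical Schur algebras $\Gamma^a\Mat_n(\K)$ with $a\leq n$. These have finite global dimension \cite{AB}, and they are semisimple in all but finitely many characteristics. It remains to bound the projective dimension of $\bar\Lambda$ over $\Lambda_\K$.

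The module $\Mat_n(A_\K/I)$ has a free resolution of length $2$ over $\Mat_n(A_\K)$. Let $Q_\bullet$ be the corresponding simplicial module. As a simplicial vector space, it is homotopy equivalent to the constant one on $\Mat_n(A_\K/I)$. Every functor preserves simplicial homotopies, so $\Gamma^nQ_\bullet$ resolves $\bar\Lambda$. Each $\Gamma^nQ_j$ is a sum of modules $\bigotimes_i\Gamma^{\lambda_i}(A_\K^n)$ with $\sum\lambda_i=n$. At most $n$ of the $\lambda_i$ are non-zero, so each of these is a summand of $\Lambda_\K$. Finally, the normalized complex of $\Gamma^nQ_\bullet$ vanishes above degree $2n$, since $\Gamma^n$ has degree $n$ \cite{DP}.
\end{proof}

\section{A triangular basis}\label{sec:basis}

Let $\Delta=\prod_{i<j}(y_i-y_j)$. For $m\geq 0$, put
\[J^{(m)}=\bigcap_{i<j}(x_i-x_j,\,y_i-y_j)^m\subset\bA,\qquad
N_m=\Delta^{-m}J^{(m)}[x_1^{-1},\dots,x_n^{-1}].\]
We write elements of $N_m$ as finite sums $f=\sum_{\mu\in\Z^n}f_\mu x^\mu$ with $f_\mu\in\Z[\mathbf{y}][\Delta^{-1}]$. The rings $\bA/(\Delta)$ and $\bA/J^{(m)}$ have no $\Z$-torsion, so a sum of this form lies in $N_m$ as soon as it lies in $N_m\otimes\C$.

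Fix a Young subgroup $W\subset S_n$. A superscript $(W,+)$ denotes invariants, and $(W,-)$ denotes the elements which transform by the sign character.

\begin{theorem}\label{th:free}
The modules $N_m^{W,+}$ and $N_m^{W,-}$ are free over $B$.
\end{theorem}

\subsection{Leading terms}

Choose a weakly decreasing $\eta\in[0,1)^n$ whose stabilizer is $W$. To $\mu\in\Z^n$, we attach the point $a=\mu+\eta$, its stabilizer $W_\mu\subset W$, and the height $h(\mu)=\sum a_i^2$. The height is $W$-invariant, and only finitely many $\mu$ lie below any given height. For real $d>0$, let $r^+(d)=\lfloor d\rfloor$ and $r^-(d)=\lceil d\rceil-1$. Define the $W_\mu$-invariant polynomials
\[e^\pm_\mu=\prod_{a_i>a_j}(y_i-y_j)^{\min(m,\,r^\pm(a_i-a_j))}.\]
One can picture $n$ strands on the cylinder $(\mathbb{R}/\Z)\times[0,1]$, running in straight lines from $0$ to $a$. The numbers $r^\pm(a_i-a_j)$ count how often two strands meet after leaving the bottom, with or without a meeting at the top.

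\begin{lemma}\label{lem:upper}
Let $f\in N_m^{W,\pm}$, and assume that $f_\nu=0$ whenever $h(\nu)>h(\mu)$. Then $e_\mu^\pm f_\mu\in\Z[\mathbf{y}]^{W_\mu,\pm}$.
\end{lemma}
\begin{proof}
The behavior under $W_\mu$ is clear, so we need only bound the pole of $f_\mu$ along each $u=y_i-y_j$. Assume $d=a_i-a_j\geq0$. Let $\xi=x_j/x_i$, and let $\mathsf{O}$ be the localization of $\Z[\mathbf{y}]$ at the prime $(u)$. Note that $\mathsf{O}$ contains $\Q$.

Let $x^\mu g(\xi)$ be the sum of the terms of $f$ with monomials $x^\mu\xi^k$, $k\in\Z$. The ideal $(u,\xi-1)$ is homogeneous for the grading by monomials modulo powers of $\xi$, so
\[g\in u^{-m}(u,\xi-1)^m\,\mathsf{O}[\xi^{\pm1}].\]
The exponent of $x^\mu\xi^k$ has height $h(\mu)+2k(k-d)$, so only $0\leq k\leq d$ can occur. Expanding at $\xi=1$, we find
\[g=\sum_{r=0}^{\lfloor d\rfloor}g_r(\xi-1)^r,\qquad g_r\in u^{-\min(m,r)}\mathsf{O}.\]
Thus $f_\mu=g(0)$ has a pole of order at most $\min(m,\lfloor d\rfloor)$.

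This is the required bound unless the sign is $-$ and $d$ is an integer with $1\leq d\leq m$. In that case the transposition $\sigma=(i\,j)$ lies in $W$, and $g_d=f_{\sigma\mu}=-\sigma(f_\mu)$. Modulo $u^{1-d}\mathsf{O}$, we have $f_\mu\equiv(-1)^dg_d$ and $\sigma(f_\mu)\equiv(-1)^df_\mu$. Hence $2g_d\equiv0$, and the pole has order at most $d-1$.
\end{proof}

\subsection{Affine Springer fibers}

We now show that these bounds are attained over $\Z$. Let $\mathrm{Gr}=GL_n(\C((t)))/GL_n(\C[[t]])$. The diagonal torus $T$ acts with fixed points $p_\mu=t^\mu$ for $\mu\in\Z^n$, and we identify $H_T^*(\mathrm{pt};\Z)=\Z[\mathbf{y}]$. For a diagonal matrix $s$ with distinct complex entries, let
\[\mathrm{Sp}_s=\{g\in\mathrm{Gr}\mid g^{-1}t^msg\in\mathfrak{gl}_n[[t]]\}.\]
Localization writes an equivariant homology class as $\sum f_\mu[p_\mu]$ with $f_\mu\in\C(\mathbf{y})$, and we identify the class with $\sum f_\mu x^\mu$.

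\begin{theorem}[\cite{GKM1,Ki}]\label{th:GKM}
This identifies $H^T_*(\mathrm{Sp}_s;\C)$ with $N_m\otimes\C$.
\end{theorem}

\begin{lemma}\label{lem:lower}
For every $g\in\Z[\mathbf{y}]^{W_\mu,\pm}$, there is an $f\in N_m^{W,\pm}$ such that $f_\mu=g/e_\mu^\pm$, and $f_\nu=0$ unless $\nu\in W\mu$ or $h(\nu)<h(\mu)$.
\end{lemma}
\begin{proof}
Let $K^+\subset GL_n(\C[[t]])$ be the preimage of the block upper triangular group with Weyl group $W$. Let $K^-$ be its pro-unipotent radical and $L$ its block diagonal Levi subgroup. The Lie algebra $\mathfrak{k}^+$ is topologically spanned by the matrices $t^kE_{ij}$ with $k+\eta_i-\eta_j\geq0$, and $\mathfrak{k}^-$ by those with $k+\eta_i-\eta_j>0$.

Put $O^\pm=K^\pm p_\mu$. The orbit $O^+$ has fixed points $p_{w\mu}$ for $w\in W$. It fibers $L$-equivariantly over the partial flag variety $\mathcal{F}=Lp_\mu$, and $O^-$ is the fiber over $p_\mu$. Every other fixed point $p_\nu$ in $\overline{O^+}$ has $h(\nu)<h(\mu)$. Indeed, a step down in the Bruhat order reflects $-\mu$ in an affine root hyperplane separating it from a fixed alcove adjacent to $\eta$. This decreases its distance to $\eta$, unless the reflection lies in $W$.

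We next describe $Z_s^\pm=\mathrm{Sp}_s\cap O^\pm$ near $p_\mu$, as in \cite{GKM2}. Let $\mathfrak{s}=t^\mu\mathfrak{gl}_n[[t]]t^{-\mu}$. For $\kappa\in K^\pm$, the point $\kappa p_\mu$ lies in $\mathrm{Sp}_s$ if and only if $t^m(\kappa^{-1}s\kappa-s)$ vanishes in $t^m\mathfrak{k}^\pm/(t^m\mathfrak{k}^\pm\cap\mathfrak{s})$. The derivative of this equation at $p_\mu$ is
\[t^m\operatorname{ad}s\colon\ \mathfrak{k}^\pm/(\mathfrak{k}^\pm\cap\mathfrak{s})\to t^m\mathfrak{k}^\pm/(t^m\mathfrak{k}^\pm\cap\mathfrak{s}),\]
which is surjective since the entries of $s$ are distinct. Its source has the basis $t^{\mu_i-\mu_j-k}E_{ij}$ with $a_i>a_j$ and $1\leq k\leq r^\pm(a_i-a_j)$. Its kernel is spanned by those with $k\leq m$. So $Z_s^\pm$ is smooth at $p_\mu$, and the product of its tangent weights there is $e_\mu^\pm$.

We now define a class $f_s^\pm$ for each sign. By the class of a variety, we mean the sum of the classes of its components.
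\begin{itemize}
\item For $+$, regard $g$ as an element of $H^*_L(\mathcal{F};\Z)=\Z[\mathbf{y}]^{W_\mu}$. Take the closure in $\overline{O^+}\times\mathcal{F}$ of the graph of $Z_s^+\to\mathcal{F}$, cap its class with $g$, and push forward to the first factor.
\item For $-$, take the class of the closure of $Z_s^-$.
\end{itemize}
Both are supported on $\mathrm{Sp}_s\cap\overline{O^+}$, so they lie in $N_m\otimes\C$ by Theorem \ref{th:GKM}. Their coefficients at $\mu$ are $g/e^+_\mu$ and $1/e_\mu^-$ respectively. The class $f_s^-$ has no other terms indexed by $W\mu$, since $O^-$ is closed in $O^+$.

Both classes lie in the integral equivariant Chow group of $\overline{O^+}$, which is free over $\Z[\mathbf{y}]$ on the Schubert classes. The classes of the fixed points are triangular in this basis, with products of roots on the diagonal. So $f_s^\pm$ has coefficients in $\Z[\mathbf{y}][\Delta^{-1}]$, and thus lies in $N_m$.

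Finally, take the entries of $s$ algebraically independent over $\Q$. For $w\in W$, an automorphism of the field $\C$ carries $s$ to $ws$ and fixes the Schubert classes, so $f^\pm_{ws}=f^\pm_s$. On the other hand, acting by permutation matrices gives $w(f_s^+)=f^+_{ws}$ for $w\in W$, and $w(f_s^-)=f^-_{ws}$ for $w\in W_\mu$. Hence $f_s^+$ is $W$-invariant and $f_s^-$ is $W_\mu$-invariant. The required elements are
\[f=f_s^+\qquad\text{and}\qquad f=\sum_{w\in W/W_\mu}\sgn(w)\,w(gf_s^-).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:free}]
Filter $N_m^{W,\pm}$ by the largest height of an exponent which occurs. By Lemmas \ref{lem:upper} and \ref{lem:lower}, the associated graded $B$-module is the sum of the modules $\Z[\mathbf{y}]^{W_\mu,\pm}$, one for each $W$-orbit in $\Z^n$. The invariants of a Young subgroup are free over $B$, and the anti-invariants are the invariants multiplied by a product of Vandermonde determinants.
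\end{proof}

\section{Hilbert schemes}\label{sec:hilb}

Let $Y=\Hilb^n(\mathbb{A}^2_\Z)$. It is smooth over $\Z$, with geometrically irreducible fibers of dimension $2n$ \cite{Fo}. The Hilbert--Chow map $\pi\colon Y\to X$ is projective, and the determinant $\cO(1)$ of the tautological bundle is ample. The fiber of $\pi$ over a cycle supported at one point has dimension $n-1$ in every characteristic \cite{Pr}.

\begin{definition}
Let $\tilde Y$ be the normalization of $Y$ in the fraction field of $\bA$, and let $P$ be the pushforward of its structure sheaf to $Y$. Put
\[E_\lambda^\pm=P^{S_\lambda,\pm},\qquad E=(P\otimes\mathsf{T})^{S_n}=\bigoplus_\lambda E_\lambda^+.\]
\end{definition}

These are reflexive coherent sheaves, and both $\cO_Y$ and $P$ are summands of $E$. Over the open set $Y^\circ$ of configurations of distinct points, $\tilde Y$ is the $S_n$-torsor of orderings.

\subsection{Characteristic $0$}

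We will use the following results of Haiman \cite{H1,H2}, the last of which rests on \cite{BKR}.

\begin{theorem}\label{th:haiman}
The sheaf $P_\Q$ is locally free, and:
\begin{enumerate}
\item The map $f_1\wedge\dots\wedge f_n\mapsto\det(f_i(x_j,y_j))$ identifies $\cO(1)$ with the sign component of $P_\Q$. Multiplication followed by antisymmetrization is a perfect pairing $P_\Q\otimes P_\Q\to\cO(1)$.
\item We have $H^0(P_\Q(m))=J^{(m)}_\Q\otimes\sgn^m$ for $m\geq0$.
\item We have $\Ext^i(P_\Q,P_\Q)=0$ for $i>0$.
\end{enumerate}
\end{theorem}

The set $Y^\circ$ is dense in each fiber of $Y\to\Spec\Z$, so every point of codimension one lies in $Y^\circ$ or in $Y_\Q$. This gives the following principle:
\begin{itemize}
\item[$(*)$] A rational map of reflexive sheaves on $Y$ is regular, or is an isomorphism, if this is so on both $Y^\circ$ and $Y_\Q$.
\end{itemize}

\begin{lemma}\label{lem:basic}
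We have $\End(E)=\Lambda$, and $\omega_{Y/\Z}$ is trivial. On the open set where $x_1\cdots x_n$ is invertible, both $E$ and $E^\vee$ are flat over $B$.
\end{lemma}
\begin{proof}
The algebra $\Lambda$ acts on $E$. By descent, it is the whole endomorphism ring over $Y^\circ$, since the diagonals have codimension $2$ in $\Spec\bA$. This proves the first claim. The invariant form $\bigwedge_i dx_i\wedge dy_i$ trivializes $\omega_{Y/\Z}$ on $Y^\circ$, and also on $Y_\Q$ because $\pi_\Q$ is crepant. The second claim follows by $(*)$.

The same principle gives $P^{S_n,-}\cong\cO(1)$ and $H^0(P(m))=J^{(m)}\otimes\sgn^m$. It also shows that the pairing
\[E_\lambda^+\otimes E_\lambda^-\to\cO(1),\qquad f\otimes g\mapsto\sum_{w\in S_n/S_\lambda}\sgn(w)\,w(fg)\]
identifies $(E_\lambda^+)^\vee$ with $E_\lambda^-(-1)$. After we invert $x_1\cdots x_n$, division by $\Delta^m$ identifies $H^0(E_\lambda^\pm(m))$ with $N_m^{W,\pm}$ for $W=S_\lambda$. These modules are free over $B$ for all $m\geq0$ by Theorem \ref{th:free}. Since $\cO(1)$ is ample, $E_\lambda^\pm$ is flat over $B$ on this open set.
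\end{proof}

\subsection{Mixed characteristic}

The next statement lets us extend a tilting bundle across a fiber of less than half the total dimension. Its middle step is the argument of \cite{HO}.

\begin{proposition}\label{prop:extend}
Let $n\geq2$, let $(R,\fm)$ be a Noetherian local ring, and let $\pi\colon \mathsf{Y}\to\Spec R$ be projective. Assume that $\mathsf{Y}$ is regular of dimension at most $2n-1$, and that the closed fiber $Z$ has dimension at most $n-1$. Let $F$ be a reflexive coherent sheaf having $\cO_{\mathsf{Y}}$ as a summand, such that:
\begin{enumerate}
\item $F$ is locally free off $Z$, and $R^i\pi_*\sEnd F$ is supported at $\fm$ for $i>0$;
\item $F$ and $F^\vee$ have depth at least $n$ at every point of $Z$;
\item $\End F$ has depth at least $n+1$ over $R$.
\end{enumerate}
Then $F$ is locally free, and $\Ext^i(F,F)=0$ for $i>0$.
\end{proposition}
\begin{proof}
Let $G$ be $\sEnd F$ or one of its summands $F$ and $F^\vee$. By (1) and (3),
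\begin{equation}\label{eq:open}
H^i(\mathsf{Y}\setminus Z,G)=H^{i+1}_\fm(H^0(\mathsf{Y},G))=0\qquad\text{for }1\leq i\leq n-1.
\end{equation}
The bound on $\dim Z$ gives $H^i(\mathsf{Y},G)=0$ for $i\geq n$. So the long exact sequence of cohomology with supports shows that $H^n_Z(\mathsf{Y},G)=0$.

Let $G=F$ or $F^\vee$. By (2), the sheaves $\mathcal{H}^j_Z(G)$ vanish for $j<n$. For a closed point $\xi$, the group $H^n_\xi(G)$ therefore embeds in $H^0(\mathcal{H}^n_Z(G))=H^n_Z(\mathsf{Y},G)=0$. Thus $F$ and $F^\vee$ have depth at least $n+1$ at closed points.

Suppose $F$ is not locally free. Let $\xi\in Z$ be a generic point of the non-free locus, and let $d=\dim\cO_{\mathsf{Y},\xi}$. Then $F_\xi$ is a vector bundle on the punctured spectrum of a regular local ring. By local duality, $H^i_\xi(F_\xi)$ is Matlis dual to $H_\xi^{d+1-i}(F^\vee_\xi)$ for $2\leq i\leq d-1$. Since $F_\xi$ is reflexive and not free, we can take $i=\depth F_\xi$, and we obtain
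\[\depth F_\xi+\depth F^\vee_\xi\leq d+1\leq 2n.\]
By (2), this forces $d=2n-1$, so $\xi$ is closed. But then the left side is at least $2n+2$, a contradiction.

Now $\sEnd F$ is locally free, so it too has depth at least $n$ along $Z$. For $i\leq n-1$, the group $H^i(\mathsf{Y},\sEnd F)$ thus embeds in $H^i(\mathsf{Y}\setminus Z,\sEnd F)$, and \eqref{eq:open} finishes the proof.
\end{proof}

\subsection{The equivalence}

A {\bf tilting generator} is a vector bundle with no higher self-extensions, whose right orthogonal in the derived category of quasi-coherent sheaves is zero.

\begin{theorem}\label{th:main}
The sheaf $E$ is a tilting generator on $\Hilb^n(\mathbb{A}^2_\Z)$, with endomorphism algebra $\Lambda$. For $\K=\Z$ or any field, it induces an equivalence
\[\RHom(E_\K,-)\colon D^b(\Coh\Hilb^n(\mathbb{A}^2_\K))\to D^b(\Lambda_\K\mmod).\]
In particular, $\tilde Y\to Y$ is flat of degree $n!$.
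\end{theorem}
\begin{proof}
We first show, by induction on $n$, that $E$ is locally free with no higher self-extensions. The case $n=1$ is trivial. Let $X_{\mathrm{bad}}\subset X$ be the union of the image of the non-free locus of $E$ and the supports of $R^i\pi_*\sEnd E$ for $i>0$. It is closed, and it misses $X_\Q$ by Theorem \ref{th:haiman}.

For $n=n'+n''$ with $n',n''>0$, addition of cycles $X_{n'}\times X_{n''}\to X$ is \'etale on the locus where the supports are disjoint. Over this locus, $Y$ pulls back to $Y_{n'}\times Y_{n''}$, and $E^+_\lambda$ pulls back to
\[\bigoplus_{\lambda'+\lambda''=\lambda}E^+_{\lambda'}\boxtimes E^+_{\lambda''}.\]
Indeed, this sum is locally free by induction, and the identification holds over $Y^\circ$ and over $\Q$, so $(*)$ applies. By induction and the K\"unneth formula, $X_{\mathrm{bad}}$ misses the images of these \'etale maps. So it lies in the small diagonal, which consists of the cycles supported at one point.

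The set $X_{\mathrm{bad}}$ is also invariant under translations of the plane. If it is non-empty, it therefore contains the generic point $\fp$ of the small diagonal in $X_{\mathbb{F}_p}$ for some prime $p$. We apply Proposition \ref{prop:extend} to $R=\cO_{X,\fp}$ and the pullbacks of $Y$ and $E$. Both $X$ and $Y$ have dimension $2n+1$, and the closure of $\fp$ has dimension $2$. So $R$ and $Y_R$ have dimension $2n-1$, while the closed fiber has dimension $n-1$. The hypotheses hold for the following reasons:
\begin{enumerate}
\item No point of $\Spec R$ other than $\fp$ lies in $X_{\mathrm{bad}}$.
\item The function $x_1\cdots x_n$ is a unit in $R$, so $E$ and $E^\vee$ are flat over $B$ on $Y_R$ by Lemma \ref{lem:basic}. The image of $\fp$ in $\Spec B$ is the generic point of a curve in characteristic $p$, so its local ring is regular of dimension $n$. A regular system of parameters of that ring is a regular sequence on $E$ and $E^\vee$ at each point of the closed fiber.
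\item By Lemmas \ref{lem:basic} and \ref{lem:CM}, the endomorphism ring is $\Lambda_\fp$, of depth $2n-1\geq n+1$.
\end{enumerate}
We conclude that $\fp\notin X_{\mathrm{bad}}$, so $X_{\mathrm{bad}}$ is empty. Since $\Lambda$ is free over $\Z$, base change gives $\RHom(E_\K,E_\K)=\Lambda_\K$ for every $\K$.

For generation, we use the Calabi--Yau argument of \cite{BKR,BK}. Let $\K$ be an algebraically closed field. For a coherent sheaf $F$ on $Y_\K$, form the triangle
\[G(F)=\RHom(E_\K,F)\otimes^L_{\Lambda_\K}E_\K\longrightarrow F\longrightarrow C(F).\]
Its terms are bounded by Lemma \ref{lem:gldim}, and $\RHom(E_\K,C(F))=0$. If $F=\cO_\xi$ for a closed point $\xi$, all three terms are supported on a fiber of $\pi$. Serre duality and the triviality of the canonical bundle give
\[\Hom(C(\cO_\xi),G(\cO_\xi)[1])=\Hom(G(\cO_\xi),C(\cO_\xi)[2n-1])^*=0.\]
So the triangle splits. Since $\cO_\xi$ is indecomposable and $G(\cO_\xi)\neq0$, we have $\cO_\xi=G(\cO_\xi)$. For arbitrary $F$, it follows that $\RHom(\cO_\xi,C(F))=0$ for all $\xi$, and so $C(F)=0$.

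Over $\Z$, the cone $C(\cO(j))$ is a bounded coherent complex whose formation commutes with base change. It vanishes over every $\overline{\mathbb{F}}_p$, so it is zero. The bundles $\cO(j)$ generate the derived category over any base ring, and hence so does $E$. The resulting tilting equivalence restricts to the bounded coherent categories, because $Y_\K$ is regular and $\Lambda_\K$ has finite global dimension.
\end{proof}

\begin{remark}
Working over $\Z$ is essential to this proof. Over a field, the dimension $2n-1$ and the depth $n$ would each drop by one, and the inequality in Proposition \ref{prop:extend} would give no contradiction. Note also that $\tilde Y$ is defined as a normalization. We do not claim that the isospectral Hilbert scheme is itself normal in small characteristic, which is what the Garsia--Haiman form of the $n!$ theorem would require.
\end{remark}

\subsection{Other surfaces}

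Let $\K$ be an algebraically closed field of any characteristic, and $S$ a smooth connected quasi-projective surface over $\K$. Let $\rho\colon\tilde Y_S\to\Hilb^nS$ be the normalization in the function field of $S^n$. We have maps $\sigma\colon\tilde Y_S\to S^n$ and $q\colon S^n\to\Sym^nS$. For a vector bundle $M$ and a quasi-coherent sheaf $F$ on $S$, put
\[E(M)=(\rho_*\sigma^*M^{\boxtimes n})^{S_n},\qquad \Gamma^nF=(q_*F^{\boxtimes n})^{S_n}.\]

\begin{theorem}\label{th:surface}
The sheaf $E(M)$ is a vector bundle. If $M$ has rank at least $n$, then $R\pi_*\mathcal{H}om(E(M),-)$ is an equivalence from $D^b(\Coh\Hilb^nS)$ to the bounded derived category of coherent $\Gamma^n(\sEnd M)$-modules on $\Sym^nS$.
\end{theorem}
\begin{proof}
First we check that $E_\K=E(\cO^{\oplus n})$ for the plane. Both sheaves are reflexive, so it suffices to compare them in codimension one. They agree on $Y^\circ_\K$. The generic point of the remaining divisor lies in the chart of ideals $(\prod_i(x-x_i),\,y-\sum_{k<n}b_kx^k)$. Over this chart, the normalization is $\Spec\Z[\mathbf{x},b_0,\dots,b_{n-1}]$, and likewise over $\K$. Its coordinate ring is a permutation module, so taking invariants commutes with base change there.

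In general, any finite subset of $S$ has an affine neighborhood on which $M$ is trivial, and which has an \'etale map to $\mathbb{A}^2$ that is injective on the subset. The induced map of symmetric powers is \'etale at cycles supported on this subset. Near such a cycle, the Hilbert scheme, $E(M)$ and $\Gamma^n(\sEnd M)$ are pulled back from the plane. There $E(M)$ is a sum of the bundles $(E_\lambda^+)_\K$, all of which occur if the rank is at least $n$. Being a tilting generator relative to $\Sym^nS$ is an \'etale local property, so the result follows from Theorem \ref{th:main}.
\end{proof}

\begin{corollary}\label{cor:tilting}
Assume that $S$ is projective over an affine variety and has a tilting generator $U$. Then $E(U^{\oplus n})$ is a tilting generator on $\Hilb^nS$, with endomorphism algebra $\Gamma^n(\Mat_n(\End U))$.
\end{corollary}
\begin{proof}
Let $F=\sEnd(U^{\oplus n})$. The self-extensions of $E(U^{\oplus n})$ are $H^*(\Sym^nS,\Gamma^nF)$. Let $C^\bullet$ be the cosimplicial \v{C}ech resolution of $F$ for a finite affine cover. If $V$ is an affine open subset or $V=S$, then $F(V)\to C^\bullet(V)$ is a homotopy equivalence of cosimplicial vector spaces, and it remains one after we apply $\Gamma^n$. The affine case shows that $\Gamma^nC^\bullet$ resolves $\Gamma^nF$. Its terms are pushed forward from affine schemes, so they are acyclic. The case $V=S$ now gives $R\Gamma(\Gamma^nF)=\Gamma^n(F(S))$.

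For generation, choose an ample line bundle $\mathcal{L}$ with $\Ext^{>0}(U,\mathcal{L}^j)=0$ for all $j\geq1$. Then $(\mathcal{L}^j)^{\oplus n}$ has a simplicial resolution $U_\bullet$ by finite sums of copies of $U$. This is a homotopy equivalence over every affine open subset of $S$, so $E(U_\bullet)$ resolves
\[E((\mathcal{L}^j)^{\oplus n})=E(\cO^{\oplus n})\otimes\pi^*(\Gamma^n\mathcal{L})^j.\]
As in Lemma \ref{lem:gldim}, its terms are sums of summands of $E(U^{\oplus n})$. The line bundle $\Gamma^n\mathcal{L}$ is ample, so the displayed bundles generate by Theorem \ref{th:surface}.
\end{proof}

\begin{example}
Let $\ell$ be invertible in $\K$, let $S$ be the minimal resolution of $\mathbb{A}^2/(\Z/\ell\Z)$, and let $U$ be the McKay bundle. Then $\Hilb^nS$ has a tilting generator with endomorphism algebra $\Gamma^n(\Mat_n(A_\K\rtimes\Z/\ell\Z))$. This algebra has $\bA_\K\rtimes G(\ell,1,n)$ as an idempotent truncation, and the two are Morita equivalent if $n!$ is invertible. Similarly, Beilinson's bundle gives a tilting generator on $\Hilb^n\mathbb{P}^2$ in every characteristic.
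\end{example}

\section{Cherednik algebras}\label{sec:cherednik}

Let $\mathsf{H}$ be the rational Cherednik algebra of $S_n$ over $\Z[\hbar,c]$. It is generated by $S_n$ and two alphabets $\mathbf{x},\mathbf{y}$ of commuting variables permuted by $S_n$, with
\[[y_i,x_j]=c\,(i\,j)\quad(i\neq j),\qquad [y_i,x_i]=\hbar-c\sum_{j\neq i}(i\,j).\]
We give $x_i,y_i$ degree $1$ and $\hbar,c$ degree $2$.

\begin{definition}
The Schur algebra of $\mathsf{H}$ is $\mathsf{S}=\End_{\mathsf{H}}(\mathsf{T}\otimes_{S_n}\mathsf{H})$.
\end{definition}

By the PBW theorem, $\mathsf{T}\otimes_{S_n}\mathsf{H}$ is a permutation module for $S_n$ over $\Z[\hbar,c]$. Thus $\mathsf{S}$ is free over $\Z[\hbar,c]$, its formation commutes with specialization, and $\mathsf{S}/(\hbar,c)=\Lambda$. As before, $e\mathsf{S}e=\mathsf{H}$, and this is a Morita equivalence if $n!$ is invertible.

We recall the geometric side from \cite{BFG}. Let $\mathbb{V}=T^*(\mathfrak{gl}_n\times\mathbb{A}^n)$ be the scheme of quadruples $(b_1,b_2,v,v^*)$, with moment map $\Phi=[b_1,b_2]+vv^*$. On the open set $\mathbb{V}^s$ where $v$ is a cyclic vector, $GL_n$ acts freely and $\Phi$ is smooth. The quotient of the zero fiber is $Y$. This is true over $\Z$: matrices whose commutator has rank at most one can be simultaneously triangularized over any algebraically closed field \cite{Gu}, and this forces $v^*=0$.

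Let $\mathcal{D}$ be the Rees algebra of the Weyl algebra of $\mathbb{V}$, with parameter $\hbar$, and lift $\Phi$ to it by vector fields. The quantum Hamiltonian reduction
\begin{equation}\label{eq:QHR}
\big(\mathcal{D}[c]\,/\,\mathcal{D}[c]\cdot\{\Phi(\zeta)-c\operatorname{tr}\zeta\mid\zeta\in\mathfrak{gl}_n\}\big)^{GL_n}
\end{equation}
can be localized to the stable set in two ways.
\begin{itemize}
\item After completing at $(\hbar,c)$, it gives a sheaf of $\Z[[\hbar,c]]$-algebras $\hat\cA$ on $Y$.
\item Over an algebraically closed field $\K$ of characteristic $p$, the algebra $\mathcal{D}$ is finite over the functions on $\mathbb{V}^{(1)}\times\Spec\K[\hbar]$, where $(1)$ denotes Frobenius twist. So \eqref{eq:QHR} gives a coherent sheaf of algebras $\cA$ on
\[\mathcal{Y}=\{(z,\hbar,c)\in(\mathbb{V}^s)^{(1)}\times\mathbb{A}^2\mid\Phi^{(1)}(z)=c^p-\hbar^{p-1}c\}/GL_n^{(1)}.\]
Its completion at $(\hbar,c)$ is $\hat\cA_\K$.
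\end{itemize}
Both sheaves are $\mathbb{G}_m$-equivariant. Because $\Phi$ is smooth and the action is free, they are flat over the parameters and reduce to $\cO_Y$ at $\hbar=c=0$. We write $\cA_{\hbar,c}$ and $\mathsf{S}_{\hbar,c}$ for the specializations at a point of $\K^2$. For $\hbar=1$ and $c\in\mathbb{F}_p$, this is the construction of the Azumaya algebra on $Y_\K^{(1)}$ in \cite{BFG}.

We need one more fact from characteristic $0$; see \cite{KR} and \cite[\S 6]{Lo}. The bundle $P_\C$ deforms uniquely to an equivariant locally projective $\hat\cA_\C$-module, and the graded endomorphism algebra of this module is $\mathsf{H}_\C$, as a deformation of $\bA_\C\rtimes S_n$. Depending on conventions, the parameters match after a substitution $\hbar\mapsto\pm\hbar$, $c\mapsto\pm c+j\hbar$ with $j\in\Z$. We build this substitution into \eqref{eq:QHR}.

\begin{theorem}\label{th:loc}
For every prime $p$ and all $(\hbar,c)\in\K^2$, there is an equivalence
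\[D^b(\Coh\cA_{\hbar,c})\cong D^b(\mathsf{S}_{\hbar,c}\mmod).\]
If $p>n$, the right side is $D^b(\mathsf{H}_{\hbar,c}\mmod)$.
\end{theorem}
\begin{proof}
By Theorem \ref{th:main}, the groups $\Ext^1(E,E)$ and $\Ext^2(E,E)$ vanish over $\Z$. So $E$ deforms to an equivariant locally projective $\hat\cA$-module $\hat E$, whose graded endomorphism algebra $\mathsf{S}'$ is flat over $\Z[\hbar,c]$ with $\mathsf{S}'/(\hbar,c)=\Lambda$.

We claim that $\mathsf{S}'\cong\mathsf{S}$. The parameters have degree $2$, so $\mathsf{S}'$ agrees with $\Lambda$ in degrees $0$ and $1$. In particular, the idempotent $e$ and the generators of $e\Lambda e=\bA\rtimes S_n$ have unique homogeneous lifts. These lifts satisfy the relations of $\mathsf{H}$ over $\C$, and hence over $\Z$. We obtain maps
\[\mathsf{H}\to e\mathsf{S}'e,\qquad \mathsf{T}\otimes_{S_n}\mathsf{H}\to\mathsf{S}'e,\qquad \mathsf{S}'\to\End_{\mathsf{H}}(\mathsf{S}'e),\]
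where the second uses that $\mathsf{T}$ is the degree $0$ part of $\Lambda e$. Each in turn is a map of flat, non-negatively graded $\Z[\hbar,c]$-modules which is an isomorphism modulo $(\hbar,c)$. So each is an isomorphism, and the claim follows.

Now pass to $\K$. The scheme $\mathcal{Y}$ is projective over an affine scheme which $\mathbb{G}_m$ contracts to a point. So every non-empty closed invariant subset meets the locus $\hbar=c=0$. By the graded form of Grothendieck's existence theorem, $\hat E_\K$ is the completion of an equivariant coherent $\cA$-module $\tilde E$. The locus where $\tilde E$ is not locally projective is closed, invariant and disjoint from $\hbar=c=0$, so it is empty. The graded Nakayama lemma gives $\RHom(\tilde E,\tilde E)=\mathsf{S}_\K$.

Let $F=\cA\otimes\cO_{\mathcal{Y}}(j)$, and consider the cone of
\[\RHom(\tilde E,F)\otimes^L_{\mathsf{S}_\K}\tilde E\to F.\]
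It is bounded above, with equivariant coherent cohomology. Its derived restriction to $\hbar=c=0$ vanishes by Theorem \ref{th:main}. A top non-zero cohomology sheaf would thus have support disjoint from that locus, so the cone is zero. These modules $F$ generate the derived category after specialization at any $(\hbar,c)$. Hence $\tilde E_{\hbar,c}$ is a locally projective tilting generator with endomorphism algebra $\mathsf{S}_{\hbar,c}$.

Finally, $\mathsf{S}_{\hbar,c}$ is filtered with associated graded algebra $\Lambda_\K$. It is therefore Noetherian of finite global dimension by Lemma \ref{lem:gldim}, and the tilting equivalence restricts to the bounded categories.
\end{proof}

\end{document}
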